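# A Narasimhan–Seshadri theorem for reduced curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a reduced complex projective curve with arbitrary singularities. We prove that a torsion free sheaf on $X$, of any multirank, is polystable if and only if it has a projectively flat Hermitian metric outside a neighbourhood of the singular points which satisfies an explicit condition on their links. Every Simpson moduli space of $X$ is then homeomorphic to a space of unitary representations, with one compact local factor for each singular point. For nodal curves this determines when the moduli space is nonempty and what its connected components are. Already when all ranks are at most two, these components can have any finitely presented fundamental group.

## 1. Introduction

The Jacobian of a smooth complex curve is the space of unitary characters of its fundamental group. In 1965 Narasimhan and Seshadri [NS] extended this description to every rank: polystable bundles correspond to projective unitary representations. Donaldson [D1] gave a proof in terms of Hermitian metrics, and Mehta and Seshadri [MS] treated parabolic bundles. The correspondence is now known on normal projective varieties [CW], a class which contains no singular curve.

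For singular curves the algebraic side of the correspondence is available. Oda and Seshadri [OS] compactified the Jacobian of a nodal curve, Seshadri [Se] constructed moduli of torsion free sheaves on reduced curves, and Simpson [Si] did so on every projective scheme. López Martín [LM] described the rank one part of Simpson's compactified Jacobian $\overline M^d(X)$ for tree-like curves and reduced Kodaira fibers. She observed that $\overline M^d(X)$ has further components, made of sheaves whose rank varies from one irreducible component of $X$ to another, and she left their description as an open problem. Sheaves of constant rank on reducible nodal curves had been studied by Teixidor [T1], [T2].

Much less is known about the unitary side. The fundamental group of $X$ does not suffice. A cuspidal cubic is simply connected, and Bhosle [B2] showed that even on a nodal curve stable bundles of degree zero need not come from unitary representations. The closest earlier work is by Bhosle, Biswas and Hurtubise [BBH]. They prove a correspondence for Grassmannian framed bundles and outline one for generalized parabolic bundles, and hence for nodes, using the moment map of the Grassmannian of $r$-planes in $\mathbb C^{2r}$. Biswas and Hurtubise [BH] study a nodal degeneration of the space of flat connections by means of framed parabolic bundles. We know of no earlier correspondence for general singularities.

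Here we give one for every reduced curve, every multirank and every polarization. We remove a small neighbourhood of each singular point and look for a projectively flat metric on the remaining surface. The sections of the sheaf near the singular points form a closed subspace of the Hilbert space of sections on the links. The Szegő kernel of this subspace defines a connection on the links. We call the metric *balanced* if this connection is the restriction of the Chern connection.

The paper is arranged in the following way. Section 2 recalls the moduli spaces and fixes the notation. Section 3 constructs the Szegő connection and proves that a sheaf with a balanced metric is polystable.

Section 4 contains the main results. Every polystable sheaf has a balanced metric, unique up to automorphisms (Theorem 4.1). The whole Simpson moduli space is then homeomorphic to the space of solutions, up to conjugation, of one equation in a unitary group for each component of $X$ (Theorem 4.2). A singular point enters these equations through a compact space that depends only on its local ring, with chosen coordinates on its branches, and on the ranks.

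Section 5 makes the description explicit for nodal curves. The moduli space maps onto a polyhedral set with connected fibers (Theorem 5.2). This determines, for all nodal curves, the connected components asked for in [LM]. We also count the irreducible components when the polarization is generic and no component of $X$ is rational (Proposition 5.3).

The last section treats ranks at most two. Every projective scheme defined by squarefree quadratic monomials is homeomorphic to a union of connected components of $\overline M^d(X)$, for some nodal curve $X$ with rational components (Theorem 6.1).

Several ideas come from elsewhere. The existence proof follows the continuity method of [NS] (see also [N]), applied to Bhosle's generalized parabolic bundles [B1]. Our boundary condition is a moment map equation for the loop group acting on the Grassmannian of [PS], and the gluing along circles is modelled on [D2], [MW] and [AMM]. At a node this moment map reduces to the one used in [BBH]. Equations involving orthonormal bases of sections occur in [BG] and [W], and the word "balanced" is borrowed from the latter.

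## 2. The Simpson moduli spaces of a reduced curve

Let $X$ be a reduced projective curve over $\mathbb C$. Let $\nu\colon\tilde X=\bigsqcup_{v\in I}C_v\to X$ be its normalization and $g_v$ the genus of $C_v$. The *multirank* of a torsion free sheaf $F$ is the vector $r=(r_v)$ of its generic ranks. For $\theta\in\mathbb Q^I$ we put $\theta(F)=\sum_v\theta_vr_v$.

**Definition 2.1.** A torsion free sheaf $F$ is *$\theta$-semistable* if $\chi(F)=\theta(F)$ and $\chi(G)\le\theta(G)$ for every subsheaf $G$. It is *$\theta$-stable* if the inequality is strict for $0\ne G\ne F$, and *$\theta$-polystable* if it is a direct sum of $\theta$-stable sheaves.

Consider a polarization of degree $\eta_v$ on $C_v$. For sheaves of multirank $r$ and Euler characteristic $\chi$, Simpson's stability is $\theta$-stability with $\theta_v=\eta_v\chi/\sum_w\eta_wr_w$. Tensoring by a line bundle translates $\theta$ by its multidegree, so every $\theta$ can be brought to this form.

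By [Si] there is therefore a projective moduli space $M(X,r,\theta)$ whose points are the $\theta$-polystable sheaves of multirank $r$. We give it the classical topology. A holomorphic family of semistable sheaves lifts locally to the Quot scheme, so it defines a continuous map to $M(X,r,\theta)$. With $\eta=\sum\eta_v$, the compactified Jacobian of [LM] is
$$\overline M^d(X)=\bigsqcup_{\sum\eta_vr_v=\eta}M(X,r,\theta),\qquad \theta_v=\frac{\eta_v\,(d+\chi(\mathcal O_X))}{\eta}.\tag{2.1}$$

**Notation.** We write $e(t)=\exp(2\pi it)$. We fix a finite set $S\subset X$ that contains the singular points and meets every irreducible component. The points of $B=\nu^{-1}(S)$ are called *branches*. We put $B_v=B\cap C_v$, and $r_b=r_v$ for $b\in B_v$.

We choose disjoint closed coordinate discs $D_b=\{|z_b|\le1\}$ centred at the branches. The circle $T_b=\partial D_b$ is parametrized and oriented by $z_b=e(t)$, $t\in\mathbb R/\mathbb Z$, and $T=\bigsqcup T_b$. The complement of the open discs is $\Sigma=\bigsqcup\Sigma_v$, so that $\partial\Sigma=-T$. We fix a real two-form $\omega$, compactly supported in the interior of $\Sigma$, with integral $1$ on each $\Sigma_v$. Finally, $c\ge1$ is an integer such that $\nu_*\mathcal O_{\tilde X}(-cB)\subset\mathcal O_X$.

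A *pair* $(E,W)$ consists of a vector bundle $E$ on $\tilde X$ and an $\mathcal O_X$-submodule $W$ of $H^0(E/E(-cB))$. The sections of $\nu_*E$ whose class lies in $W$ form a torsion free sheaf $F(E,W)$, and
$$\chi(F(E,W))=\chi(E(-cB))+\dim W.\tag{2.2}$$
Every torsion free sheaf $F$ has this form, with $E=\nu^*F/\text{torsion}$.

A frame of $E$ near each branch identifies $H^0(E/E(-cB))$ with
$$J=\bigoplus_{b\in B}J_b,\qquad J_b=(\mathbb C[z]/z^c)^{r_b}.$$
We regard $J_b$ as the space of vector polynomials of degree $<c$, with the inner product of $L^2(T_b,dt)$.

Let $X_c$ be the curve obtained from $\tilde X$ by contracting the subscheme $cB$ to a single point [F]. Its local ring at this point is $\mathbb C+\mathcal O(-cB)$, so on $X_c$ *every* vector subspace $W$ defines a pair. There is a finite birational morphism $X\to X_c$. Direct image by this morphism preserves Euler characteristics and multiranks. It gives a bijection on saturated subsheaves, since these are determined by their generic fibers. It therefore preserves $\theta$-stability.

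## 3. Hermitian metrics on torsion free sheaves

### 3.1. The Szegő connection

Let $V$ be a smooth Hermitian bundle on $T$, whose rank may depend on the circle. An operator $Q$ between spaces of sections is *smoothing* if it has a smooth kernel $Q(t,s)$, and we then put $\operatorname{diag}Q(t)=Q(t,t)$. A smoothing endomorphism of $L^2(T,V)$ has trace $\int_T\operatorname{tr}\operatorname{diag}Q\,dt$. We write $\|Q\|^2=\operatorname{tr}(Q^*Q)$.

Choose an orthonormal frame of $V$. Let $\Pi$ be the orthogonal projector onto the Hardy space $\mathcal H_+$ of sections without negative Fourier modes. For a smooth matrix function $\varphi$, the commutator $[\Pi,\varphi]$ has on each circle the kernel $(\varphi(s)-\varphi(t))/(1-e(t-s))$, as one checks on $\varphi=z^n$. It is thus smoothing, and
$$\operatorname{diag}[\Pi,\varphi]=\frac1{2\pi i}\frac{d\varphi}{dt}.\tag{3.1}$$

We call an orthogonal projector $P$ on $L^2(T,V)$ *admissible* if $P-\Pi$ is smoothing. By the above, this does not depend on the frame. The *Szegő connection* of $P$ is the unitary connection
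$$\nabla^P=\frac d{dt}+2\pi iK,\qquad K=\operatorname{diag}(P-\Pi).$$

**Lemma 3.1.** *The connection $\nabla^P$ is independent of the frame. Let $P,P'$ be admissible projectors for $V,V'$, let $\varphi\colon V\to V'$ be smooth, and put $D\varphi=\nabla^{P'}\circ\varphi-\varphi\circ\nabla^P$. Then $P'\varphi-\varphi P$ is smoothing and*
$$\operatorname{diag}(P'\varphi-\varphi P)=\frac1{2\pi i}D\varphi.\tag{3.2}$$
*If $\varphi$ maps the image of $P$ into the image of $P'$, then*
$$\frac1{2\pi i}\int_T\operatorname{tr}(\varphi^*D\varphi)\,dt=\|P'\varphi-\varphi P\|^2.\tag{3.3}$$

*Proof.* In any frames,
$$P'\varphi-\varphi P=[\Pi,\varphi]+(P'-\Pi)\varphi-\varphi(P-\Pi),$$
so (3.2) follows from (3.1). Applied to the identity of $V$, written in two different frames, (3.2) gives the independence of the frame.

Under the last hypothesis, $Q=P'\varphi-\varphi P$ equals $P'\varphi(1-P)$. Hence $\operatorname{tr}(\varphi^*Q)=\operatorname{tr}(Q^*Q)$, and (3.3) follows from (3.2). ∎

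A *metric* on a torsion free sheaf $F$ is a Hermitian metric on the vector bundle $F|_\Sigma$, smooth up to the boundary. Let $N(F)\subset L^2(T,F|_T)$ be the closure of the space of restrictions of holomorphic sections of $F$ defined near $\nu(\bigcup D_b)$. Let $P_F$ be the orthogonal projector onto $N(F)$.

**Lemma 3.2.** *Let $F=F(E,W)$ have a metric. Then $E$ has a frame on each $D_b$ which is smooth, holomorphic in the interior, and orthonormal on $T_b$. It is unique up to a constant unitary matrix. In these frames $N(F)=W\oplus z^c\mathcal H_+$. The projector $P_F$ is admissible, and on $T_b$ the matrix $K$ is*
$$K_b(W)=\sum_jw_{j,b}(z)\,w_{j,b}(z)^*-c\cdot\mathrm{Id},\tag{3.4}$$
*where $(w_j)$ is an orthonormal basis of $W\subset J$ and $w_{j,b}$ is the component of $w_j$ in $J_b$.*

*Proof.* A holomorphic frame on $D_b$ and an orthonormal frame on $T_b$ differ by a smooth loop in $GL(r_b)$. Such a loop is the product of a unitary loop and a loop that extends holomorphically and invertibly to the disc, and the factors are unique up to a constant unitary matrix [PS, Theorem 8.1.1]. This gives the frames.

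The formula for $N(F)$ is then the definition of $F(E,W)$. Finally, $P_F-\Pi$ is the difference of the projectors onto $W$ and onto $J$. ∎

We call these frames *adapted*.

**Lemma 3.3.** *Restriction to $\Sigma$ identifies $\operatorname{Hom}(F,F')$ with the space of smooth maps $\varphi\colon F|_\Sigma\to F'|_\Sigma$ that are holomorphic in the interior and satisfy $\varphi N(F)\subset N(F')$.*

*Proof.* A morphism has these properties. Conversely, in adapted frames $\varphi z^c\mathcal H_+\subset\mathcal H_+$, so $z^c\varphi$ extends holomorphically to the discs. By Morera's theorem $\varphi$ extends to a meromorphic, hence rational, map $E\to E'$ with poles in $B$. The inclusion $\varphi N(F)\subset N(F')$ says that it maps $F$ into $F'$ at the points of $S$. ∎

### 3.2. General properties of balanced metrics

Given a metric on $F$, we denote by $\nabla$ its Chern connection and put $R=\frac i{2\pi}\nabla^2$. Let $\lambda_v=\theta_v+g_v-1$.

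**Definition 3.4.** A metric on $F$ is *$\theta$-balanced* if

a) $R=\lambda_v\,\omega\cdot\mathrm{Id}$ on each $\Sigma_v$, and

b) the restriction of $\nabla$ to $T$ is the Szegő connection of $P_F$.

We need two formulas that hold for arbitrary metrics. Let $F=F(E,W)$, and write $\nabla=d/dt+a$ on $T$ in adapted frames. Extending the connection over the discs gives
$$\deg E|_{C_v}=\int_{\Sigma_v}\operatorname{tr}R-\frac1{2\pi i}\sum_{b\in B_v}\int_{T_b}\operatorname{tr}a\,dt.\tag{3.5}$$
By (3.4) and (2.2), $\int_T\operatorname{tr}K\,dt=\dim W-\dim J=\chi(F)-\chi(E)$. The first formula is therefore
$$\chi(F)=\int_\Sigma\operatorname{tr}R+\sum_vr_v(1-g_v)+\frac1{2\pi i}\int_T\operatorname{tr}(\nabla^{P_F}-\nabla)\,dt.\tag{3.6}$$

For the second, let $\varphi\colon F|_\Sigma\to F'|_\Sigma$ be holomorphic. Then $\nabla\varphi$ has type $(1,0)$, so
$$\|\nabla\varphi\|^2:=\frac i{2\pi}\int_\Sigma\operatorname{tr}\big(\nabla\varphi\wedge(\nabla\varphi)^*\big)$$
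is nonnegative and vanishes only for parallel $\varphi$. Stokes' theorem for $\operatorname{tr}(\varphi^*\nabla\varphi)$, with $\partial\Sigma=-T$, gives
$$\int_\Sigma\operatorname{tr}\big(\varphi^*(R'\varphi-\varphi R)\big)=\|\nabla\varphi\|^2+\frac1{2\pi i}\int_T\operatorname{tr}(\varphi^*\nabla\varphi).\tag{3.7}$$

**Proposition 3.5.** *Let $F$ and $F'$ have $\theta$-balanced metrics.*

1. *$F$ is $\theta$-polystable.*
2. *The morphisms $F\to F'$ are the parallel maps $\varphi$ on $\Sigma$ with $P_{F'}\varphi=\varphi P_F$. In particular, the adjoint of a morphism is a morphism.*
3. *Two $\theta$-balanced metrics on $F$ have the same Chern connection and differ by an automorphism of $F$.*

*Proof.* 1. By (3.6), $\chi(F)=\theta(F)$. Let $\iota\colon G\to F$ be a saturated subsheaf. Give it the induced metric, with Chern connection $\nabla^G$, and apply (3.7) to $\iota$. The left side is $\sum\lambda_vr_v(G)-\int_\Sigma\operatorname{tr}R^G$. On $T$, condition b) for $F$ gives
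$$\nabla\iota=D\iota+\iota\,(\nabla^{P_G}-\nabla^G).$$
Since $N(G)\subset N(F)$, we may use (3.3) for the first term. Using (3.6) for $G$ we obtain
$$\theta(G)-\chi(G)=\|\nabla\iota\|^2+\|P_F\iota-\iota P_G\|^2.$$
So $F$ is semistable. If the left side vanishes, then $\iota^*$ is parallel and $\iota^*P_F=P_G\iota^*$. By Lemma 3.3, $\iota^*$ is a retraction of $F$ onto $G$. Hence $F$ is polystable.

2. For a morphism $\varphi$, formulas (3.7) and (3.3) give $0=\|\nabla\varphi\|^2+\|P_{F'}\varphi-\varphi P_F\|^2$. The converse is Lemma 3.3.

3. By 2, the identity $(F,h)\to(F,h')$ is parallel, and its adjoint $\sigma$ is an endomorphism of $F$. It is positive and parallel, so $\sigma^{1/2}$ is a polynomial in $\sigma$. Thus $\sigma^{1/2}$ is an automorphism of $F$, and it pulls $h$ back to $h'$. ∎

## 4. The unitary description of the moduli space

**Theorem 4.1.** *Let $X$ be a reduced complex projective curve and let $\theta\in\mathbb Q^I$. A torsion free sheaf on $X$ has a $\theta$-balanced metric if and only if it is $\theta$-polystable. The metric is unique up to automorphisms of the sheaf.*

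To state the consequence for moduli spaces, fix $r$. For $x\in S$ let $\mathrm{Gr}_x$ be the projective scheme of all $\mathcal O_{X,x}$-submodules $W$ of $\bigoplus_{\nu(b)=x}J_b$. For such a $W$ and a branch $b$ over $x$, solve
$$\frac{dY_b}{dt}=-2\pi i\,K_b(W)\,Y_b,\qquad Y_b(0)=\mathrm{Id}.$$
Let $m_b(W)=Y_b(1)\in U(r_b)$. It is the monodromy of the Szegő connection.

We write $W\sim W'$ if there are smooth loops $\gamma_b\colon T_b\to U(r_b)$, equal to the identity at $z_b=1$, which carry $W\oplus z^c\mathcal H_+$ to $W'\oplus z^c\mathcal H_+$. By (3.2) such loops intertwine the two Szegő connections. So $\gamma_b=Y_b'Y_b^{-1}$, where $Y_b'$ is the solution for $W'$, and $m_b(W)=m_b(W')$. Since $Y_b$ depends continuously on $W$, the relation is closed. Hence
$$\Lambda_x=\mathrm{Gr}_x/\!\sim$$
is a compact Hausdorff space. It has an action of $\prod_{\nu(b)=x}U(r_b)$ and continuous equivariant maps $m_b\colon\Lambda_x\to U(r_b)$.

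**Theorem 4.2.** *The moduli space $M(X,r,\theta)$ is homeomorphic to the quotient by $\mathbf U=\prod_vU(r_v)$ of the subspace of*
$$\prod_{x\in S}\Lambda_x\times\prod_{v\in I}U(r_v)^{2g_v}$$
*defined by the equations*
$$\prod_{j=1}^{g_v}[A_{v,j},A'_{v,j}]\prod_{b\in B_v}m_b=e(-\theta_v)\cdot\mathrm{Id},\qquad v\in I.\tag{4.1}$$

Here the branches of each component are taken in any fixed order. If two curves have isomorphic germs at their singular points, we can choose discs and coordinates that correspond under the isomorphisms. This gives the following.

**Corollary 4.3.** *The homeomorphism type of $M(X,r,\theta)$ depends only on $r$, on $\theta$ modulo $\mathbb Z^I$, on the genera $g_v$, on the analytic types of the singular points, and on the distribution of their branches among the components.*

The two theorems are proved in Subsection 4.1, after three examples.

**Example 4.4.** Let $X$ be smooth and connected, let $S$ be one point, and let $c=1$. If $\pi$ is the projector onto $W\subset\mathbb C^r$, the loop $\pi+z(1-\pi)$ carries $\mathcal H_+$ to $W\oplus z\mathcal H_+$. So $\Lambda_x$ is a point with $m_b=\mathrm{Id}$, and Theorem 4.2 is the theorem of Narasimhan and Seshadri.

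**Example 4.5.** At an ordinary cusp we may take $c=2$, and $W$ is any subspace of $\mathbb C^r\oplus z\mathbb C^r$. If its projector has blocks $\pi_{jk}$, then
$$K(W)=z^{-1}\pi_{01}+(\pi_{00}+\pi_{11}-2)+z\,\pi_{10}.$$
Thus $m_b$ is the monodromy of the meromorphic connection $d+K\,dz/z$, which has a pole of order at most two at the branch. For a general singularity the pole has order at most $c$.

**Example 4.6.** Let $X$ consist of $n$ lines in $\mathbb P^n$ through one point, in independent directions. Take $c=1$, all $r_v=1$, and all $\theta_v\notin\mathbb Z$. If $\pi$ is the projector onto $W\subset\mathbb C^n$, then $m_b=e(-\pi_{bb})$. The equations say that the diagonal entries of $\pi$ are the fractional parts $\{\theta_v\}$. So the compactified Jacobian is the symplectic quotient of the Grassmannian $\mathrm{Gr}(k,n)$ by $U(1)^n$, where $k=\sum\{\theta_v\}$.

For $n=3$ and $k=2$ it is one point. The corresponding sheaf is a twist of the dualizing sheaf. It is stable and not invertible, and it should be added to the list in [LM, §5.4].

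### 4.1. Proof of Theorems 4.1 and 4.2

Let $Z\subset\prod_x\mathrm{Gr}_x\times\prod_vU(r_v)^{2g_v}$ be the compact set defined by (4.1). We write its points as $p=(W,A)$, with $W=\bigoplus W_x\subset J$.

**Lemma 4.7.** *Each $p\in Z$ defines a pair $(E_p,W)$ and a balanced metric on $F_p=F(E_p,W)$. Every pair of multirank $r$ whose sheaf has a balanced metric arises in this way. We have*
$$\deg E_p|_{C_v}=\lambda_vr_v-\sum_{b\in B_v}\int_{T_b}\operatorname{tr}K_b(W)\,dt.\tag{4.2}$$
*The pairs $(E_p,W)$ are pulled back from a holomorphic family by a continuous map. In particular $p\mapsto F_p$ is a continuous map $\Psi\colon Z\to M(X,r,\theta)$.*

*Proof.* Choose a base point $y_v\in\Sigma_v$ and a standard system of loops and of paths to the points $z_b=1$. Consider Hermitian bundles on $\Sigma_v$ with an orthonormal frame at $y_v$ and a unitary connection with $R=\lambda_v\omega\cdot\mathrm{Id}$. They are classified by their holonomies $A_{v,j},A'_{v,j},m_b$, subject only to (4.1). To see this, tensor with a fixed line bundle of opposite curvature to reduce to flat bundles, and note that $\lambda_v\equiv\theta_v \pmod{\mathbb Z}$.

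So $p$ gives such a bundle $V$ on $\Sigma$, and the connection makes it holomorphic. Transport the frame to the points $z_b=1$. It extends uniquely to an orthonormal frame on $T_b$ in which the connection is $d/dt+2\pi iK_b(W)$.

Now $K_b(W)$ is a Laurent polynomial, and this connection is the restriction of the holomorphic connection $d+K_b(W)\,dz/z$. Since $V$ is flat near $T$, the trivialization extends to a parallel, hence holomorphic, isomorphism on a collar. We use it to glue $V$ to the trivial bundles on the discs. The result is $E_p$. The standard frames are adapted, so the metric is balanced, and (4.2) is (3.5).

Conversely, take a pair with a balanced metric. Choose orthonormal frames at the $y_v$, and the adapted frames that agree with their transports at $z_b=1$. This gives a point $p\in Z$. The resulting isomorphism $E\simeq E_p$ is continuous and holomorphic outside $T$, hence holomorphic.

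Finally, the gluing makes sense when the $K_b$ are arbitrary matrix Laurent polynomials of the same degrees, independent of $W$, and the $A$'s are invertible matrices satisfying (4.1). These data form an analytic space over which the construction is holomorphic, and $Z$ maps continuously to it. ∎

In the next two statements we assume $X=X_c$, so that $W$ is an arbitrary subspace of $J$. We fix $w=\dim W$ and the degrees $d_v=\deg E|_{C_v}$. Let $Z^s$ be the open subset of $Z$ where $(E_p,W)$ has these invariants and $F_p$ is stable. We put
$$\delta=1+\dim_{\mathbb C}\mathrm{Gr}(w,J)+\sum_vr_v^2(g_v-1).$$

**Lemma 4.8.** *$Z^s$ is a smooth manifold on which $\mathbf U/U(1)$ acts freely, and the quotient has real dimension $2\delta$. Two points of $Z^s$ define isomorphic pairs only if they lie in the same orbit.*

*Proof.* Let $\Phi\colon\mathrm{Gr}(w,J)\times\prod U(r_v)^{2g_v}\to\mathbf U$ be the left side of (4.1). Since $\int_T\operatorname{tr}K\,dt$ is an integer, $\Phi$ takes values in the subgroup $\mathbf U_0$ where the product of the determinants is $1$. We claim that $\Phi$ is a submersion to $\mathbf U_0$ at every $p\in Z^s$. Let $\xi=(\xi_v)\in\operatorname{Lie}\mathbf U$ be orthogonal to all the variations $\dot\Phi\,\Phi^{-1}$. We must show that $\xi$ is a scalar, the same on all components.

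Write $\Phi_v=q_1\cdots q_k$, where the $q_j$ are the commutators and the $m_b$. Each factor can be conjugated without changing the others. For $m_b$ this is done by acting on $W$ with a constant unitary matrix at $b$ alone. The corresponding variations are
$$\operatorname{Ad}(q_1\cdots q_{j-1})(\zeta-\operatorname{Ad}(q_j)\zeta),\qquad\zeta\in\mathfrak u(r_v).$$
By induction on $j$, $\xi_v$ commutes with every $q_j$.

For a factor $[A,A']$, varying $A$ and $A'$ gives the variations $\operatorname{Ad}(A)(\zeta-\operatorname{Ad}(A')\zeta)$ and $\operatorname{Ad}(AA')(\zeta-\operatorname{Ad}(A^{-1})\zeta)$. It follows that $\xi_v$ commutes with $A$ and $A'$. Thus $i\xi$ extends to a parallel Hermitian endomorphism $s$ of $F_p|_\Sigma$.

Now vary $W$, and put $P=P_{F_p}$. We have
$$m_b^{-1}\dot m_b=-2\pi i\int_0^1Y_b^{-1}\dot K_bY_b\,dt,\qquad \dot K=\operatorname{diag}\dot P.$$
So the orthogonality says that $\operatorname{tr}(s\dot P)=0$. Here $\dot P=L+L^*$, where $L$ is any linear map from $W$ to its orthogonal complement in $J$, extended by zero. Put $Q=(1-P)sP$. Using both $L$ and $iL$ we get
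$$\operatorname{tr}(L^*Q)=0\quad\text{for all such }L.$$

Write $s=u+u^*$ on $T$, where $u$ has no negative Fourier modes. Then $Q=Q_++Q_-$, with
$$Q_+=(1-P)uP,\qquad Q_-=(1-P)u^*P.$$
Since $u$ preserves $\mathcal H_+$ and $z^c\mathcal H_+$, the operator $Q_+$ is one of the maps $L$. So $\operatorname{tr}(Q_+^*Q)=0$.

On the other hand $s$ is parallel on $T$, so $\operatorname{diag}[P,s]=0$ by (3.2). As $[P,s]=Q^*-Q$, we obtain
$$0=\operatorname{tr}(u[P,s])=\operatorname{tr}(Q_+Q^*)-\operatorname{tr}(Q_-^*Q).$$
Therefore $\operatorname{tr}(Q_-^*Q)=0$ as well, and $Q=0$. By Lemma 3.3, $s$ is an endomorphism of the stable sheaf $F_p$, hence a scalar. This proves the claim.

An element of $\mathbf U$ that fixes $p$ defines an automorphism of $F_p$, so it is a scalar. The quotient is thus a manifold of dimension
$$2\dim_{\mathbb C}\mathrm{Gr}(w,J)+\sum2g_vr_v^2-2\Big(\sum r_v^2-1\Big)=2\delta.$$

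Let $\varphi$ be an isomorphism between the pairs of $p$ and $p'$. By Proposition 3.5 it is parallel and $\varphi^*\varphi$ is a scalar, so we may suppose it is an isometry. It carries adapted frames to adapted frames, so it is constant on each disc. These constants are its values at the base points $y_v$, and they form an element of $\mathbf U$ carrying $p$ to $p'$. ∎

**Proposition 4.9.** *Suppose $Z^s\neq\emptyset$. If a pair $(E,W)$ has invariants $r,(d_v),w$ and $F(E,W)$ is stable, then $F(E,W)$ has a balanced metric.*

*Proof.* The stack of pairs with these invariants is a Grassmann bundle over a product of stacks of vector bundles on smooth curves. It is smooth and irreducible of dimension $\delta-1$, and stability of $F(E,W)$ is an open condition on it. So there is a family of pairs with stable sheaves, over a connected variety $\mathcal Q$, that contains both the given pair and a pair coming from $Z^s$. Let $\mathcal Q'\subset\mathcal Q$ be the nonempty set where the sheaf has a balanced metric.

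The set $\mathcal Q'$ is closed, because it is the inverse image of the compact set $\Psi(Z)$ under the map $\mathcal Q\to M(X,r,\theta)$.

To see that it is open, take one of its points. The pair at this point comes from some $p\in Z^s$. Its automorphisms are scalars, so its miniversal deformation space $\mathrm{Def}$ is a smooth germ of complex dimension $\delta$. Choose a slice at $p$ for the action of $\mathbf U/U(1)$. By Lemma 4.7 and versality, the pairs on the slice are induced by a continuous map to $\mathrm{Def}$.

By Lemma 4.8 this is an injective map between manifolds of the same dimension. By invariance of domain it is open. So the sheaves of all small deformations of the pair have balanced metrics. Hence $\mathcal Q'$ is open, and $\mathcal Q'=\mathcal Q$. ∎

We return to an arbitrary $X$. Components of rank zero play no role, and we discard them. The next lemma will supply a starting point for the continuity method. We put $J_v=\bigoplus_{b\in B_v}J_b$.

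**Lemma 4.10.** *Let $F(E,W)$ be stable, let $d_v=\deg E|_{C_v}$, and regard $W$ as a subspace of $J$ by means of any frames. One can multiply each $J_v$ by a positive number so that the image $W_0$ of $W$ satisfies*
$$\sum_{b\in B_v}\int_{T_b}\operatorname{tr}K_b(W_0)\,dt=\lambda_vr_v-d_v\qquad\text{for all }v.$$

*Proof.* Put $\tau_v=\theta_vr_v-\chi(E(-cB)|_{C_v})$. By (3.4), the required equation says that the diagonal block at $J_v$ of the projector onto $W_0$ has trace $\tau_v$.

By (2.2), $\sum\tau_v=\dim W$. For $\emptyset\ne I'\subsetneq I$, apply stability to the subsheaf of sections supported on the components in $I'$. This gives
$$\dim\Big(W\cap\bigoplus_{v\in I'}J_v\Big)<\sum_{v\in I'}\tau_v.\tag{4.3}$$

Let $\Omega$ be a Plücker vector of $W$, let $y\in\mathbb R^I$ act on $J_v$ by $\exp(y_v)$, and put
$$f(y)=\log\|\exp(y)\Omega\|-\sum\tau_vy_v.$$
This function is unchanged when the same number is added to all the $y_v$. Its critical points are the solutions of our equations, with $W_0=\exp(y)W$.

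Order the components so that $y_1\ge\dots\ge y_k$. Take a basis of $W$ adapted to the filtration by the subspaces $W_j=W\cap\bigoplus_{v>j}J_v$. It shows that $\Omega$ has a nonzero component of the weight $n\in\mathbb Z^I$ determined by $\sum_{v>j}n_v=\dim W_j$ for all $j$. Hence
$$f(y)\ge\text{const}+\sum_{j=1}^{k-1}(y_j-y_{j+1})\Big(\sum_{v>j}\tau_v-\dim W_j\Big).$$
By (4.3), $f$ tends to infinity with $\max y_v-\min y_v$. So it has a minimum. ∎

*Proof of Theorem 4.1.* By Proposition 3.5 only existence remains. An orthogonal sum of balanced metrics is balanced, so we may take $F=F(E,W)$ stable.

On each $C_v$ we add to $B$ four new branches $b_1,\dots,b_4$, with small discs in the interior of $\Sigma_v$ that avoid the support of $\omega$. We regard $F$ as a stable sheaf on the curve $X_c$ associated with this larger set of branches. It is defined by a pair $(E^+,W^+)$, where $E^+|_{C_v}=E(b_2+b_4)$ and
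$$W^+=W\oplus\bigoplus_v\big(J_{b_1}\oplus zJ_{b_2}\oplus J_{b_3}\oplus zJ_{b_4}\big).$$
We construct a point of $Z^s$ with the invariants of this pair.

Let $(b,b')$ be $(b_1,b_2)$ or $(b_3,b_4)$. For a Hermitian matrix $\alpha$ with spectrum in $(0,1)$ and a unitary matrix $u$, put
$$W(\alpha,u)=\{(\sqrt{1-\alpha}\,f,\ u\sqrt\alpha\,f):f\in\mathbb C^{r_v}\}\oplus zJ_b\oplus zJ_{b'}.$$
It has the same dimension as $J_b\oplus zJ_{b'}$. By (3.4), $K_b=-\alpha$ and $K_{b'}=u\alpha u^{-1}-1$. Hence
$$m_b=e(\alpha),\qquad m_{b'}=um_b^{-1}u^{-1},\qquad\operatorname{tr}K_b+\operatorname{tr}K_{b'}=-r_v.\tag{4.4}$$
Every element of $SU(r_v)$ is a commutator $[m,u]$, and multiplying $m$ by a scalar we may assume that $1$ is not an eigenvalue of $m$. So $m_bm_{b'}$ can be any element of $SU(r_v)$.

We now make the following choices.

- At the old branches we take the subspace $W_0$ of Lemma 4.10, and we take all the $A$'s equal to the identity.
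- At $(b_3,b_4)$ we take $\alpha$ with distinct eigenvalues and $u$ generic. Then only scalars commute with both $m_{b_3}$ and $m_{b_4}$.
- At $(b_1,b_2)$ we choose $\alpha$ and $u$ so that (4.1) holds. This is possible because, by Lemma 4.10, the product of the other $m_b$ on $C_v$ has determinant $e(-\theta_vr_v)$.

We obtain a point $p\in Z$. By (4.2) and (4.4), $E_p$ has degree $d_v+2r_v$ on $C_v$, as $E^+$ does. An endomorphism of $F_p$ is parallel, so it is a scalar on each component. These scalars preserve $W_0$, hence $W$. They therefore define an endomorphism of $F$, and so they are all equal. Since $F_p$ is polystable, it is stable. By Proposition 4.9, $F$ has a metric which is balanced for the larger set of branches.

It remains to fill in the new discs. On a new disc $D_b$ the sheaf $F$ is a vector bundle. In an adapted frame of this bundle, $N(F)$ has the Hardy space of $T_b$ as an orthogonal summand, so $K_b=0$. The frame is thus parallel along $T_b$. It extends to a parallel orthonormal frame on an outer collar, and the extended frame is holomorphic by Morera's theorem. Declaring it orthonormal on $D_b$ extends the metric smoothly and flatly. The extended metric is balanced for the original set $B$. ∎

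*Proof of Theorem 4.2.* By Theorem 4.1 and Lemma 4.7, $\Psi\colon Z\to M(X,r,\theta)$ is a continuous surjection. Since the sheaves $F_p$ are polystable, $\Psi(p)=\Psi(p')$ means that $F_p\simeq F_{p'}$. By Proposition 3.5 this holds if and only if there is a parallel isometry over $\Sigma$ carrying $N(F_p)$ to $N(F_{p'})$.

After acting by $\mathbf U$ we may suppose that this isometry is the identity at the base points. Its existence then says exactly that $A=A'$ and $W_x\sim W'_x$ for all $x$, where $p=(W,A)$ and $p'=(W',A')$. So $\Psi$ has the same fibers as the projection of $Z$ onto the quotient in the statement. Both maps are continuous surjections between compact Hausdorff spaces, and the theorem follows. ∎

## 5. Nodal curves

In this section $X$ is nodal and $c=1$. By Example 4.4, smooth points of $S$ contribute nothing.

### 5.1. The description at a node

**Proposition 5.1.** *Let $x$ be a node with branches $b,b'$. The points of $\Lambda_x$ correspond bijectively to the triples $(m_b,m_{b'},u)$, where $m_b\in U(r_b)$, $m_{b'}\in U(r_{b'})$ and*
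$$u\colon\operatorname{Im}(m_b-1)\to\operatorname{Im}(m_{b'}-1)$$
*is a bijective isometry with $um_b=m_{b'}^{-1}u$.*

*Proof.* Every subspace $W$ of $\mathbb C^{r_b}\oplus\mathbb C^{r_{b'}}$ is a submodule. In each factor, multiply by $z^{-1}$ the orthogonal complement of the projection of $W$. This replaces $W$ by an equivalent subspace that surjects onto both factors.

Given a triple, write $m_b=e(\alpha)$ with the spectrum of $\alpha$ in $[0,1)$, and put
$$W=\ker(m_b-1)\oplus\ker(m_{b'}-1)\oplus\{(\sqrt{1-\alpha}\,f,\ u\sqrt\alpha\,f):f\in\operatorname{Im}(m_b-1)\}.\tag{5.1}$$
By the singular value decomposition, each subspace that surjects onto both factors has this form for exactly one triple. As in (4.4), its monodromies are $m_b$ and $m_{b'}$.

For these subspaces $-K$ is constant with spectrum in $[0,1)$, so it is determined by the monodromy. If two of them are equivalent, the loops $Y'Y^{-1}$ are therefore trivial and the subspaces are equal. ∎

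A polystable sheaf on a nodal curve is thus a projective unitary local system on each punctured component, together with an isometry between the nontrivial parts of the two monodromies at each node.

### 5.2. Connected and irreducible components

At each node $x$ label the branches so that $r_b\le r_{b'}$, and put $n_x=r_b$. A point $a_x\in\operatorname{Sym}^{n_x}U(1)$ determines two conjugacy classes. The class $\mathcal C_b$ has spectrum $a_x$. The class $\mathcal C_{b'}$ has spectrum $a_x^{-1}$, completed by $r_{b'}-r_b$ eigenvalues equal to $1$. Let
$$\Delta(X,r,\theta)\subset\prod_x\operatorname{Sym}^{n_x}U(1)$$
be the set of $(a_x)$ for which each equation (4.1) has a solution with $m_b\in\mathcal C_b$ for all $b$.

This set is explicit. For $g_v\ge1$ the only condition at $v$ is the determinant equation
$$\prod_{b\in B_v}\det\mathcal C_b=e(-\theta_vr_v).$$
For $g_v=0$ one adds the finite list of linear inequalities on the logarithms of the eigenvalues found by Agnihotri and Woodward [AW] and Belkale [Be]. They are indexed by nonzero Gromov–Witten numbers of Grassmannians. So $\Delta(X,r,\theta)$ is a finite union of images of rational convex polytopes.

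**Theorem 5.2.** *The spectra of the monodromies define a continuous surjection $M(X,r,\theta)\to\Delta(X,r,\theta)$ with connected fibers. In particular, $M(X,r,\theta)$ is nonempty if and only if $\Delta(X,r,\theta)$ is, and their connected components correspond bijectively.*

*Proof.* Continuity and surjectivity follow from Theorem 4.2 and Proposition 5.1.

Fix $(a_x)$. For conjugacy classes $\mathcal C_j$ of $SU(r)$, the product map $SU(r)^{2g}\times\prod\mathcal C_j\to SU(r)$ on the left side of (4.1) has connected fibers [AMM, Theorem 7.2]. After multiplying the matrices by scalars, this shows that the solutions $(A,m)$ of (4.1) with $m_b\in\mathcal C_b$ form a connected set.

The triples with spectrum $a_x$ form one orbit of $U(r_b)\times U(r_{b'})$ in $\Lambda_x$. This orbit is a bundle over $\mathcal C_b\times\mathcal C_{b'}$, whose fiber is a product of unitary groups. So the fiber of the moduli space over $(a_x)$ is connected. The last assertion follows because both spaces are compact Hausdorff. ∎

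Together with (2.1), this determines the connected components of $\overline M^d(X)$ for every polarized nodal curve. The next result extends to arbitrary multirank the counts of [OS] in rank one and of [T1], [T2] in constant rank.

**Proposition 5.3.** *Let $X$ be connected, with all $g_v\ge1$ and all $r_v\ge1$. Suppose that $\sum\theta_vr_v\in\mathbb Z$, and that $\sum\theta_vr'_v\notin\mathbb Z$ for every integer vector $0\le r'\le r$ other than $0$ and $r$. Then $M(X,r,\theta)$ has pure dimension $1+\sum_vr_v^2(g_v-1)+\sum_xr_br_{b'}$, and the number of its irreducible components is*
$$\sum_{\mathcal T}\ \prod_{x\in\mathcal T}n_x,$$
*where $\mathcal T$ runs through the spanning trees of the dual graph of $X$.*

*Proof.* All semistable sheaves are stable. Call a sheaf *maximal* if it is $F(E,W)$, where each $W_x$ has dimension $r_{b'}$ and surjects onto both factors. The pair is then determined by the sheaf. So the stable maximal sheaves with a given multidegree of $E$, if there are any, form an irreducible constructible set of the stated dimension, and these sets are disjoint.

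Their union is dense. Indeed, enlarging $E$ at $b$ removes the summand $\ker(m_b-1)$ from (5.1) without changing the sheaf. After this $\dim W_x=r_{b'}$, and a generic deformation of $W_x$ surjects onto both factors. It remains to count the multidegrees that occur.

A sheaf is maximal when the matrix $\alpha$ in (5.1) has spectrum in $(0,1)$ at every node. Put $y_b=\operatorname{tr}\alpha\in(0,n_x)$ and $y_{b'}=n_x-y_b$. By (4.2),
$$\chi(E|_{C_v})=\theta_vr_v+\sum_{b\in B_v}y_b.$$
If these numbers are integers, then the determinant equations hold, and (4.1) can be solved because $g_v\ge1$. We must therefore count the integer points in the relative interior of a translate of the zonotope $\sum_x[0,n_x]\,\partial x$, where $\partial x\in\mathbb Z^I$ is the boundary of the edge $x$.

This zonotope is tiled by integer translates of the parallelepipeds $\sum_{x\in\mathcal T}[0,n_x]\,\partial x$, one for each spanning tree [Sh]. After our translation, on each facet of a tile the sum of the coordinates over some nonempty $I'\subsetneq I$ is congruent to $\sum_{I'}\theta_vr_v$ modulo $\mathbb Z$. So no facet contains an integer point. The $\partial x$ with $x\in\mathcal T$ are a basis of the lattice of vectors with sum zero. Hence the tile of $\mathcal T$ contains $\prod_{x\in\mathcal T}n_x$ integer points. ∎

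## 6. The case of rank at most two

In rank one the equations (4.1) are linear in the angles. We now show that rational components of rank two change the situation completely.

Let $\mathcal K$ be a flag complex with vertices $1,\dots,n$, that is, a simplicial complex whose simplices are the cliques of its graph of edges. Let $\mathbb P_{\mathcal K}\subset\mathbb P^{n-1}$ be defined by the equations $y_iy_j=0$, for the pairs $i\ne j$ that are not edges.

**Theorem 6.1.** *There are a connected nodal curve $X$ with smooth rational components, a multirank $r$ with all $r_v\le2$, a polarization and a degree $d$, such that the part of $\overline M^d(X)$ of multirank $r$ is homeomorphic to $\mathbb P_{\mathcal K}$.*

We first solve (4.1) on one component.

**Lemma 6.2.** *Let $x,y\in(-\frac12,\frac12)$. Consider matrices $m_1,m_2,m_3\in U(2)$, each having $1$ as an eigenvalue, with*
$$m_1m_2m_3=-\mathrm{Id},\qquad\det m_2=-e(x),\qquad\det m_3=-e(y).$$
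*They exist if and only if $s=\tan\pi x\,\tan\pi y$ lies in $[0,1]$. They are then unique up to conjugation, and $\det m_1=e(-x-y)$. They act irreducibly if $0<s<1$. If $s=0$, the lines $\operatorname{Im}(m_2-1)$ and $\operatorname{Im}(m_3-1)$ are orthogonal.*

*Proof.* For $j=2,3$ write $m_j=1+(a_j-1)\pi_j$, where $a_j=\det m_j$ and $\pi_j$ is a projector of rank one. The pair is determined up to conjugation by $s=\operatorname{tr}(\pi_2\pi_3)\in[0,1]$. The condition on $m_1$ is that $-1$ be an eigenvalue of $m_2m_3$. This reads
$$(1+a_2)(1+a_3)+(a_2-1)(a_3-1)s=0,$$
that is, $s=\tan\pi x\,\tan\pi y$. The other assertions follow. ∎

*Proof of Theorem 6.1.* Put $\varepsilon=1/4n$. In the curve we construct, every node lies on a component of rank one, so all the numbers $n_x$ are $1$. We call $\det m_b$ the *eigenvalue* of the branch $b$. The two branches of a node have inverse eigenvalues. Every component of rank two has $\theta_v=1/2$ and three branches, numbered as in Lemma 6.2.

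Some branches will be called entrances or exits, and each of these comes with a root of unity $\kappa$. The *flow* $x\in\mathbb R/\mathbb Z$ through such a branch is defined by writing its eigenvalue as $\kappa\,e(x)$ for an entrance, and as $\kappa\,e(-x)$ for an exit. We use three kinds of pieces.

A *connector* is a line of rank one with two nodes. It forces the product of the eigenvalues of the two adjacent branches to be $e(\theta_v)$. When it joins an exit to an entrance we take $e(\theta_v)=\kappa\kappa'$, and the two flows are then equal.

A *valve* is a line of rank two whose first branch meets a line of rank one with $\theta_v=-\varepsilon$ and no other node. Then $\det m_1=e(-\varepsilon)$. If we write $\det m_2=-e(x)$ and $\det m_3=-e(y)$ with $x,y\in(-\frac12,\frac12]$, we get $x+y\equiv\varepsilon$. The value $x=\frac12$ is impossible, since $m_2=1$ would force $y=0$; the same holds for $y=\frac12$. The case $x+y=\varepsilon-1$ would give $s>1$. So Lemma 6.2 leaves exactly $0\le x\le\varepsilon$ and $y=\varepsilon-x$.

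We make the second branch of the valve an entrance with $\kappa=-1$, and the third an exit with $\kappa=-e(\varepsilon)$. A valve thus transmits the flow and confines it to $[0,\varepsilon]$.

A *crossing* of $i$ and $j$ consists of two lines of rank two whose first branches are joined by a connector with $\theta_v=0$. On each line the second branch is an entrance and the third is an exit, both with $\kappa=-1$. The first line carries the entrance for $i$ and the exit for $j$, with flows $x_i,x_j$. The second carries the entrance for $j$ and the exit for $i$, with flows $x'_j,x'_i$.

Suppose that these four flows lie in $[0,\varepsilon]$. Lemma 6.2 gives $x_ix_j=x'_ix'_j=0$, and the connector gives $x_i-x_j=x'_i-x'_j$. So the crossing transmits both flows, and requires one of them to be zero.

Now take a line of rank one with $n$ exits and $\theta_v=\varepsilon$, called the source. Take another with $n$ entrances and $\theta_v=-\varepsilon$, called the sink. On both we put $\kappa=1$. We join them by $n$ *wires*. The $i$-th wire passes through one crossing with the $j$-th wire for each non-edge $\{i,j\}$. It has at least one valve, and it has a valve before and after each crossing. Consecutive pieces are joined by connectors. This defines $X$, $r$ and $\theta$. The flow is constant along each wire, and the flows that occur form the set
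$$|\mathcal K|=\Big\{x\in\mathbb R_{\ge0}^n:\ \sum x_i=\varepsilon,\ \ x_ix_j=0\text{ for the non-edges}\Big\}.$$

Given $x\in|\mathcal K|$, the matrices on each component are unique up to conjugation. We normalize them, and we choose a unit vector in each line $\operatorname{Im}(m_b-1)$.

- On a line of rank one the vector is $1$.
- On a valve the vectors of $m_2$ and $m_3$ are $(1,0)$ and $(\sqrt s,\sqrt{1-s})$. That of $m_1$ is chosen to depend continuously on the flow.
- On the first line of a crossing we take
$$m_1=\operatorname{diag}(e(-x_i),e(x_j)),\quad m_2=\operatorname{diag}(-e(x_i),1),\quad m_3=\operatorname{diag}(1,-e(-x_j)),$$
with the coordinate vectors. On the second line we exchange $i$ and $j$.

For $t\in U(1)^n$ we define a point $p(x,t)\in M(X,r,\theta)$. The isometries $u$ match the chosen vectors, except at the first node of the $i$-th wire, where we multiply by $t_i$.

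The map $p$ is continuous. Indeed, on each closed simplex of $|\mathcal K|$ the eigenvalue at a node is $e(\alpha)$ for a continuous function $\alpha$ with values in $[0,1]$, and the vectors $f$ and $uf$ extend continuously to the points where it equals $1$. The corresponding point of the local space is represented by the hyperplane orthogonal to $(\sqrt\alpha\,f,-\sqrt{1-\alpha}\,uf)$, which varies continuously.

We now compute the set of points with given flows $x$. Let $\Gamma$ be the graph whose vertices are the irreducible summands of the representations on the components, and whose edges are the nodes with eigenvalue different from $1$. The stabilizer of the normalized matrices is a torus with one factor for each vertex. The choices of the isometries $u$, modulo this torus, therefore form $H^1(\Gamma,U(1))$.

In $\Gamma$, different wires meet only at the source and the sink, because the matrices of a crossing are diagonal. If $0<x_i<\varepsilon$, the $i$-th wire is an unbroken path with some leaves attached. If $x_i$ is $0$ or $\varepsilon$, it is cut at each valve. So every point with flows $x$ has the form $p(x,t)$. Moreover $p(x,t)=p(x,t')$ if and only if $t_i/t'_i$ is the same for all $i$ with $x_i>0$.

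Thus $p$ has the same fibers as the continuous surjection
$$|\mathcal K|\times U(1)^n\to\mathbb P_{\mathcal K},\qquad(x,t)\mapsto[\sqrt{x_1}\,t_1:\dots:\sqrt{x_n}\,t_n].$$
Hence $M(X,r,\theta)$ is homeomorphic to $\mathbb P_{\mathcal K}$.

Finally, twist by a line bundle so that all $\theta_v>0$, and choose positive integers $\eta_v$ proportional to them. Attach to $X$ one more line, with rank zero and with polarization of degree $\sum\eta_v(r_v-1)>0$. The moduli space does not change, and it is now one of the terms in (2.1). ∎

**Corollary 6.3.** *Every finitely presented group is the fundamental group of a connected component of $\overline M^d(X)$, for some polarized nodal curve $X$ with rational components. The sheaves of a single multirank can form any prescribed positive number of connected components.*

*Proof.* The space $\mathbb P_{\mathcal K}$ is a union of coordinate subspaces, which intersect in the same pattern as the closed simplices of $\mathcal K$. All their nonempty intersections are projective spaces, hence simply connected. By van Kampen's theorem, the connected components of $\mathbb P_{\mathcal K}$ correspond to those of $\mathcal K$ and have the same fundamental groups. Every finite simplicial complex becomes a flag complex after barycentric subdivision. ∎
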